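# A quasi-polynomial time algorithm approximating the pathwidth of planar graphs within a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every small separation of a suitably connected plane graph is close to one obtained by choosing a few ports and joining them by shortest paths of the radial graph. From this we derive an algorithm that, given a planar graph on $n$ vertices, finds in time $n^{O(\log n)}$ a path decomposition whose width is within an absolute constant factor of the optimum. The best previously known ratio was $O(\log n)$. The result extends to planar cutwidth and to pathwidth on every fixed surface.

## 1 Introduction

A *path decomposition* of a graph $G$ is a sequence of vertex sets, called *bags*, such that every edge lies in some bag and the bags containing any given vertex form a non-empty interval. Its *width* is the size of a largest bag minus one. The *pathwidth* of $G$ is the minimum width of a path decomposition. Computing it is NP-hard even for planar graphs of maximum degree three [14].

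For general graphs, Bansal, Katzelnick and Schwartz [1] achieve the approximation ratio $\log^{1+o(1)} n$, and Bonnet [5] recently proved that every constant ratio is NP-hard to achieve. For planar graphs, the branchwidth algorithm of Seymour and Thomas [18] approximates treewidth within a constant factor. Turning a tree decomposition into a path decomposition loses a logarithmic factor [4], so the ratio for planar pathwidth is $O(\log n)$. Groenland, Joret, Nadara and Walczak [11] replace this loss by a factor proportional to the treewidth, which helps when the treewidth is very small. To our knowledge, no ratio $o(\log n)$ has been obtained for all planar graphs, even in quasi-polynomial time.

This paper addresses the question whether planar pathwidth can be approximated within a constant factor. We give such an approximation in time $n^{O(\log n)}$. More generally, for $1\le q\le\log n$, we achieve the ratio $O((\log n)/q)$ in time $n^{O(q)}$. The same holds for planar cutwidth. Thus Bonnet's hardness for these two parameters does not extend to planar graphs unless NP $\subseteq$ DTIME$(n^{O(\log n)})$. We do not obtain a constant ratio in polynomial time, and we make no attempt to optimize the constant.

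Our treatment of separators resembles that of Grigoriev, Kobayashi, Tamaki and van der Zanden [10]. They view the minimal separators of a triconnected plane graph as cycles of its *latching graph*, and generate potential maximal cliques by choosing ports and joining them by paths. They list every solution, so their output may be exponential. We place ports along a separator at a regular spacing and keep only one shortest path for each pair of ports. This leaves quasi-polynomially many candidates. If the graph is *solid* with respect to a set of terminals, then every small separation splits the terminals almost as some candidate does (Section 3). Every planar graph is a tree of solid parts and small parts (Section 4).

The main difficulty is in combining these parts. A part may carry many subgraphs of large pathwidth, attached through narrow separators. An optimal decomposition may leave some of them waiting until its bags have become small, and there are too many choices to guess which. We instead define, for each bag size, a canonical set of subgraphs that are too expensive at that size. We show that they can be cut off at a cost proportional to that size (Section 5).

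Several devices are borrowed. Solidity is a variant of the unbreakability of Cygan et al. [7], and our use of Menger's theorem follows Bellenbaum and Diestel [2]. The signed weights in Lemma 4 are due to Park and Phillips [15], and the uncrossing in Lemma 1 to Bienstock and Seymour [3]. Dividing a layout into hills and valleys is familiar from Liu's work on trees [12]. Labelling a tree decomposition from the leaves upward also appears in [11].

## 2 Preliminaries

**Graphs.** Graphs are simple unless stated otherwise, and logarithms are binary. For a vertex set $Y$, we write $N(Y)$ for the set of vertices outside $Y$ with a neighbor in $Y$, and $N[Y]=Y\cup N(Y)$. The function $Y\mapsto|N(Y)|$ is submodular.

A *separation* is a partition $(A,S,B)$ of the vertex set, with empty parts allowed, such that no edge joins $A$ and $B$. Its *order* is $|S|$. A set $S$ *separates* $P$ from $Q$ if it meets every path from $P$ to $Q$. It is allowed to intersect $P$ and $Q$. The minimum size of such a set, $\operatorname{cut}(P,Q)$, is computable by a maximum flow algorithm.

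**Path decompositions.** Let $w(G)$ be the pathwidth of $G$ plus one, and put $w(Y)=w(G[Y])$ and $w(\emptyset)=0$. We use three standard facts: $w$ is monotone under inclusion, it is the maximum of its values on the components, and $w(Y)\le w(Y\setminus S)+|S|$. In each case the corresponding decomposition is easy to construct.

**Lemma 1.** *Let $A_0=\emptyset,A_1,\dots,A_m=V(G)$ be vertex sets, not necessarily nested, with $|N(A_i)|\le x$ and $w(A_{i+1}\setminus A_i)\le y$ for all $i$. Then $w(G)\le y+2x$. Given decompositions of the differences, a decomposition of $G$ can be found in time polynomial in $m$ and $|V(G)|$.*

*Proof.* Suppose $A_i\not\subseteq A_{i+1}$, so that $1\le i\le m-2$. If $|N(A_i\cap A_{i+1})|\le|N(A_i)|$, replace $A_i$ by the intersection. Otherwise submodularity gives $|N(A_i\cup A_{i+1})|<|N(A_{i+1})|$, and we replace $A_{i+1}$ by the union. No difference $A_{j+1}\setminus A_j$ grows, and the pair $(\sum_j|N(A_j)|,\sum_j|A_j|)$ decreases lexicographically. After polynomially many steps the sets are nested.

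Now concatenate the decompositions of the differences, adding $N(A_i)\cup N(A_{i+1})$ to every bag used for $A_{i+1}\setminus A_i$. This is a path decomposition, since a vertex that enters some $N(A_i)$ stays in these neighborhoods until its own difference is reached. ∎

Small pathwidth can be computed exactly.

**Theorem 2** (Fürer [9]). *In time $2^{O(k^2)}n$ one can find a path decomposition of width at most $k$ or decide that none exists.*

**Plane graphs.** Let $G$ be a connected plane graph with at least one edge. As in the latching graph [10], we join vertices of $G$ through the faces they share. Our graphs need not be triconnected, so two vertices may be joined in several ways. To tell these apart, we route each connection through a node placed in its face.

The result is the standard *radial graph* $R$. It is a bipartite plane multigraph whose nodes are the vertices and faces of $G$, with one edge for each corner of each face. The faces of $R$ correspond to the edges of $G$.

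An edge set of $R$ is *even* if every node has even degree in it. We add such sets modulo two. By planar duality, an even set $z$ divides $E(G)$ into two *sides*, with $z$ consisting of the corners that lie between edges of different sides. Every bipartition of $E(G)$ arises in this way. A vertex of $G$ is incident with $z$ exactly when it has edges on both sides.

We also need some counting.

**Proposition 3.** *Let $G$ be a connected planar graph and $S\subseteq V(G)$.*

1. *If $D_1,\dots,D_m$ are disjoint connected sets avoiding $S$, then $\sum_i|N(D_i)\cap S|\le2(m+|S|)$.*
2. *If $S\ne\emptyset$, then at most $2|S|$ components of $G-S$ have three or more neighbors. The other components have at most $4|S|$ distinct neighborhoods.*

*Proof.* For part 1, contract the sets and apply the edge bound for bipartite planar graphs. The first assertion of part 2 follows from $3m\le2(m+|S|)$. For the second, there are at most $|S|$ neighborhoods of size one. Those of size two are the edges of a simple planar graph on $S$, so there are at most $3|S|$ of them. ∎

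## 3 Generating approximate separations in plane graphs

In this section $G$ is a connected plane graph on $n\ge2$ vertices, $X\subseteq V(G)$ is a non-empty set of *terminals*, and $\sigma\ge3$ is an integer.

Fix an edge $e_x$ incident with each terminal $x$. An even set $z$ divides $X$ into two *classes*, according to the side containing $e_x$. Let $\|z\|$ be the size of a smaller class. The symmetric difference of a class of $z$ and a class of $z'$ is a class of $z+z'$. Hence
$$\|z+z'\|\le\|z\|+\|z'\|.$$

**Definition.** The set $X$ is *$\sigma$-solid* in $G$ if the following conditions hold.

1. Every cycle $\gamma$ of $R$ with $|\gamma|\le2\sigma$ edges satisfies $\|\gamma\|\le2|\gamma|$.
2. For every set $S$ of one or two vertices, those components of $G-S$ that contain at most 8 terminals contain at most 24 terminals altogether.

Every even set is an edge-disjoint union of cycles. So the first condition gives $\|z\|\le2|z|$ for every even set $z$ with $|z|\le2\sigma$.

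**Lemma 4.** *In polynomial time we can either confirm that $X$ is $\sigma$-solid or find a separation $(A,S,B)$ with $|S|\le\sigma$ such that each of $A$ and $B$ contains more than $2|S|$ terminals.*

*Proof.* The second condition is tested directly. If it fails for $S$, collect components with at most 8 terminals until their total exceeds 8. This total is at most 16, so more than 8 terminals remain in other components. This gives the separation.

For the first condition, fix a face $e_0$ of $R$. For every terminal $x$, fix a path from $e_x$ to $e_0$ in the dual of $R$. Give each directed edge of $R$ the weight equal to the number of these paths crossing it from left to right, minus the number crossing from right to left. Up to sign, the weight of a directed cycle $\gamma$ is the size of one of its classes. Thus $\|\gamma\|$ is the distance from this weight to the nearest multiple of $|X|$.

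By dynamic programming over the end nodes, the length and the weight modulo $|X|$, we search for a closed walk of length $l\le2\sigma$ for which this distance exceeds $2l$. If there is none, the condition holds. Otherwise decompose the walk into cycles and back-and-forth traversals of single edges. The latter have weight zero, so one of the cycles $\gamma$ has $\|\gamma\|>2|\gamma|$.

Let $S$ consist of the $|\gamma|/2$ vertices of $G$ on $\gamma$. Divide the other vertices into $A$ and $B$ according to the side containing their edges. Each class has more than $4|S|$ terminals, so each of $A$ and $B$ has more than $3|S|$. ∎

For every pair of nodes of $R$, fix one shortest path between them. We call it a *latch* and call its ends *ports*. An *$r$-gon* is an even set that is a sum of at most $r$ latches. For an integer $p\ge1$, let $\mathcal N_p$ be the family of all classes of all $\lfloor12p/\sigma\rfloor$-gons. It contains $\emptyset$ and $X$. By trying all choices of ports, we can generate it in time $n^{O(1+p/\sigma)}$.

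The next theorem says that this family approximates every separation of order at most $p$.

**Theorem 5.** *Suppose $X$ is $\sigma$-solid, and let $(A,S,B)$ be a separation of order $j\le p$. Then some $P\in\mathcal N_p$ satisfies*
$$|P\mathbin\triangle(A\cap X)|\le140j.$$
*If $j\le\sigma/3$, then $P$ can be chosen from $\{\emptyset,X\}$.*

*Proof.* The case $j=0$ is trivial since $G$ is connected. Let $z$ be the even set one of whose sides consists of the edges with an end in $A$. Every vertex of $G$ incident with $z$ lies in $S$, and one class of $z$ agrees with $A\cap X$ outside $S$.

Remove cycles of length two or four from $z$ as long as possible, and let $z_0$ be the remainder. We first bound $\|z+z_0\|$. One class of $z+z_0$ is contained in the union of the smaller classes of the removed cycles. Each of these classes has at most 8 terminals. Each is also a union of terminals in $S$ and of the terminal sets of whole components of $G-S$. So their union lies in $S$ and in components with at most 8 terminals.

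A component of $G-S$ with neighborhood $S'$ is also a component of $G-S'$. Proposition 3 and the second condition of solidity therefore give
$$\|z+z_0\|\le j+8\cdot2j+24\cdot4j=113j.$$

The graph formed by $z_0$ is planar and has no cycle shorter than six. It has at most $j$ nodes that are vertices of $G$, and at most $|z_0|/2$ nodes that are faces. Euler's formula gives $|z_0|\le\frac32(j+|z_0|/2)$, so $|z_0|\le6j$.

Partition $z_0$ into cycles and discard those of length at most $2\sigma$. Cut each remaining cycle, of length $l$, into at most $2l/\sigma$ paths of length at most $\sigma$. Replace each path by the latch between its ends. The sum $z^*$ of these latches is a $\lfloor12j/\sigma\rfloor$-gon.

A discarded cycle $\gamma$ has $\|\gamma\|\le2|\gamma|$. The sum of a path $\omega$ and its latch is an even set with at most $2|\omega|\le2\sigma$ edges, so its smaller class has size at most $4|\omega|$. Hence $\|z_0+z^*\|\le4|z_0|\le24j$.

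It follows that a class of $z^*$ differs from $A\cap X$ in at most $j+113j+24j\le140j$ terminals. If $j\le\sigma/3$, then $|z_0|\le2\sigma$. In that case every cycle is discarded and $z^*$ is empty. ∎

## 4 Decomposing a planar graph into solid parts

From now on $G$ is a connected plane graph on $n\ge2$ vertices.

**Definition.** A *$\sigma$-decomposition* of $G$ is a rooted tree in which every node $t$ has a connected vertex set $D_t$, its *cell*, and a non-empty subset $W_t\subseteq D_t$, its *core*, subject to the following conditions.

1. The cell of the root is $V(G)$. The cells of the children of $t$ are the components of $G[D_t\setminus W_t]$.
2. $|N(D_t)|\le3\sigma$.
3. Either $|W_t|\le\sigma$, or $X_t=W_t\cup N(D_t)$ is $\sigma$-solid in $G_t=G[N[D_t]]$.

We call $t$ *thin* if $|W_t|\le\sigma$ and *solid* otherwise. The cores partition $V(G)$. The cells of two nodes, neither an ancestor of the other, are disjoint and non-adjacent.

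**Theorem 6.** *For every $\sigma\ge3$, a $\sigma$-decomposition can be computed in polynomial time.*

*Proof.* Given a cell $D$ with $|N(D)|\le2\sigma+1$, we find a core such that the children satisfy the same bound. Put $M=N(D)$ and $G'=G[N[D]]$. We maintain a non-empty set $X$, with $M\subseteq X\subseteq V(G')$, such that every component of $G'-X$ has at most $2\sigma$ neighbors. Initially $X=V(G')$. We repeatedly apply Lemma 4 to $G'$ and $X$.

Suppose $X$ is $\sigma$-solid. If $X\ne M$, take $X\setminus M$ as the core. If $X=M$, then $D$ is a component of $G'-X$, so $|M|\le2\sigma$. In that case take any single vertex of $D$ as the core.

Otherwise we obtain a separation $(A,S,B)$. Suppose each of $A$ and $B$ contains more than $|S|$ vertices of $M$. Then take $S\cap D$ as the core. It is non-empty, because $D$ is connected and every vertex of $M$ has a neighbor in $D$. Each child has its neighbors in $S\cup(M\cap A)$ or in $S\cup(M\cap B)$, so it has fewer than $|M|$ of them.

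In the remaining case we may assume $|M\cap B|\le|S|$. Let $S'$ be a minimum set separating $X\setminus B$ from $X\setminus A$ in $G'$. Then $|S'|\le|S|$. By Menger's theorem there are $|S'|$ disjoint paths between these two sets, each meeting $S'$ once. Let $A'$ be the union of the components of $G'-S'$ that meet $X\setminus B$, and let $B'$ be the union of the others. Replace $X$ by
$$X'=(X\cap A')\cup S'\cup(M\cap B').$$
This set contains $M$ and $X\cap A$. Since $X\cap A'\subseteq A$ and $M\cap B'\subseteq B$, we have $|X'|\le|X\cap A|+2|S|<|X|$. Hence the process terminates.

It remains to check the invariant. A component of $G'-X'$ inside $B'$ has its neighbors in $S'\cup(M\cap B')$, a set of size at most $2\sigma$. A component $K'$ inside $A'$ lies in a component $K$ of $G'-X$, and
$$N(K')\subseteq(N(K)\setminus B')\cup(S'\cap K).$$
For each $u\in S'\cap K$, the path through $u$ continues within $B'$ to a vertex of $X$. It therefore meets $N(K)\cap B'$. The paths are disjoint, so $|S'\cap K|\le|N(K)\cap B'|$, and $|N(K')|\le|N(K)|$. ∎

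We say that a node $t$ is *full* for a vertex set $Z$ if $t$ is thin or
$$|W_t\setminus Z|+|N(Z)\cap D_t|\le48\sigma.$$
Cells that are not full can be cut away from $Z$ cheaply.

**Lemma 7.** *Let $Z\subseteq V(G)$, and let $\mathcal Q$ be a set of nodes, none an ancestor of another. Suppose that no node of $\mathcal Q$ is full for $Z$ and that each of their cells meets $Z$. Then*
$$\sum_{u\in\mathcal Q}|N(D_u)\cap Z|\le700\,|N(Z)|.$$

*Proof.* For $u\in\mathcal Q$, the connected set $D_u$ meets $Z$. It is not contained in $Z$, since $u$ is not full. Hence it contains a vertex of $N(Z)$, and so $|\mathcal Q|\le|N(Z)|$.

Put $j_u=|N(Z)\cap N[D_u]|$. Vertices of $N(Z)$ inside the cells contribute at most $|N(Z)|$ to $\sum_uj_u$. By Proposition 3, the others contribute at most $4|N(Z)|$. It therefore suffices to prove $|N(D_u)\cap Z|\le140j_u$.

If $j_u>\sigma/3$, this follows from $|N(D_u)|\le3\sigma$. Otherwise consider the separation of $G_u$ given by $Z$, $N(Z)$ and the remaining vertices. It has order $j_u$, and $u$ is solid. By Theorem 5, one of $X_u\cap Z$ and $X_u\setminus Z$ has size at most $140j_u$. Since $u$ is not full,
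$$|X_u\setminus Z|\ge|W_u\setminus Z|>48\sigma-j_u>140j_u.$$
Thus $|N(D_u)\cap Z|\le|X_u\cap Z|\le140j_u$. ∎

## 5 Approximating the planar pathwidth

Fix integers $k\le n$ and $\sigma\ge3$ and a $\sigma$-decomposition of $G$. Put $c=10^5$. A child $s$ of $t$ is *heavy* if $|D_s|>|D_t|/2$ and *light* otherwise. A node has at most one heavy child.

**Good nodes.** Working from the leaves upward, we decide for every node $t$ and every $h\in\{0,\dots,k\}$ whether $t$ is *$h$-good*. We then define
$$Y_h(t)=\begin{cases}W_t\cup\displaystyle\bigcup_{s\text{ child of }t}Y_h(s)&\text{if $t$ is $h$-good,}\\[2mm] \emptyset&\text{otherwise.}\end{cases}$$
The set $Y_h(t)$ is the part of the cell that the algorithm can handle with budget $h$.

Thin nodes are always good. Let $t$ be solid. The *levels* are the numbers $\varphi=\sigma,2\sigma,4\sigma,\dots$ not exceeding $h+\sigma$. For a level $\varphi$, put
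$$h_\varphi=h+\sigma-\varphi,\qquad U_\varphi=\bigcup_{s\text{ light child of }t}Y_{h_\varphi}(s),\qquad V_\varphi=W_t\cup U_\varphi .$$
Thus the light children get a smaller budget at a higher level. If $\varphi$ is the last level, put $V_{2\varphi}=\emptyset$.

Generate the family $\mathcal N_{k+54\sigma}$ for $G_t$ and $X_t$, and intersect its members with $W_t$. Call the resulting family $\mathcal N$. For each level $\varphi$, define a graph $\Gamma_\varphi$ as follows, with all cuts taken in $G[D_t]$.

- Its vertices are the sets $P\in\mathcal N$ with $\operatorname{cut}(P,W_t\setminus P)\le c\varphi$.
- Two vertices $P,P'$ are adjacent if $\operatorname{cut}(P\mathbin\triangle P',\,D_t\setminus V_{2\varphi})\le c\varphi$.

The node $t$ is *$h$-good* if $\Gamma_\varphi$ has a path from $\emptyset$ to $W_t$ for every level $\varphi$. All these decisions can be made in time $n^{O(1+k/\sigma)}$.

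We first show that good nodes yield narrow decompositions.

**Lemma 8.** *Let $t$ be solid and $h$-good, and let $d\ge0$. Suppose $w(Y_{h'}(s))\le8ch'+d$ for every light child $s$ and every $h'\le h$. Then every level $\varphi$ satisfies*
$$w(V_\varphi)\le8ch_\varphi+d+4c\varphi .$$

*Proof.* We use downward induction on $\varphi$. Put $b=8ch_\varphi+d$. The cells of the children are pairwise non-adjacent, so $w(U_\varphi)\le b$. We also have $w(V_{2\varphi})\le b$. Indeed, either $V_{2\varphi}$ is empty, or induction gives the bound $8c(h_\varphi-\varphi)+d+8c\varphi=b$.

Let $PP'$ be an edge of $\Gamma_\varphi$. Delete at most $c\varphi$ vertices separating $P\mathbin\triangle P'$ from $D_t\setminus V_{2\varphi}$. Consider a component of what remains of $(P\mathbin\triangle P')\cup U_\varphi$. If it meets $P\mathbin\triangle P'$, it lies in $V_{2\varphi}$. Otherwise it lies in $U_\varphi$. Hence
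$$w\bigl((P\mathbin\triangle P')\cup U_\varphi\bigr)\le b+c\varphi. \tag{1}$$

Let $P_0=\emptyset,\dots,P_m=W_t$ be a path in $\Gamma_\varphi$. Let $S_i$ be a minimum set separating $P_i$ from $W_t\setminus P_i$, so that $S_m=\emptyset$. Let $A_i$ be the union of the components of $G[V_\varphi\setminus S_i]$ that meet $P_i$. Then $A_0=\emptyset$, the set $A_i$ has at most $c\varphi$ neighbors in $V_\varphi$, and $A_i\cap W_t=P_i\setminus S_i$. Consequently
$$A_{i+1}\setminus A_i\subseteq S_i\cup(P_i\mathbin\triangle P_{i+1})\cup U_\varphi,\qquad V_\varphi\setminus A_m\subseteq U_\varphi .$$
By (1), the value of $w$ on each of these differences is at most $b+2c\varphi$. Apply Lemma 1 in $G[V_\varphi]$ to the sequence $A_0,\dots,A_m,V_\varphi$. ∎

**Lemma 9.** *For all $t$ and $h$,*
$$w(Y_h(t))\le8ch+5c\sigma(1+\log|D_t|).$$
*A decomposition attaining this bound can be computed in time $n^{O(1+k/\sigma)}$.*

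*Proof.* We use induction on $|D_t|$ and may assume that $t$ is $h$-good. Let $t=t_0,t_1,\dots,t_m$ be the maximal sequence of $h$-good nodes in which each is the heavy child of its predecessor. The cell of a light child of any $t_i$ has size at most $|D_t|/2$. By induction, these children satisfy the hypothesis of Lemma 8 with $d=5c\sigma\log|D_t|$.

Let $B_i$ be the union of $W_{t_i}$ and the sets $Y_h(s)$ for the light children $s$ of $t_i$. Then $w(B_i)\le8ch+d+4c\sigma$. For a solid node this is Lemma 8 at level $\sigma$. For a thin node it follows by deleting the core.

Now consider the sequence $\emptyset,Y_h(t_m),\dots,Y_h(t_0)$. Its consecutive differences are the sets $B_i$. Since $Y_h(t_i)=Y_h(t)\cap D_{t_i}$, each member has at most $3\sigma$ neighbors in $Y_h(t)$. Lemma 1 gives $w(Y_h(t))\le8ch+d+4c\sigma+6\sigma$, which implies the bound.

Both proofs are constructive. We store one decomposition, with at most $n$ bags, for each node, budget and level. ∎

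For the converse, we follow an optimal decomposition through the graphs $\Gamma_\varphi$. While its bags are small, consecutive candidates differ little. While they are large, the children are being processed with a reduced budget, and this justifies a single edge of $\Gamma_\varphi$.

**Lemma 10.** *Let $h\le k$. If $t$ is full for a set $Z$ and $w(Z\cap D_t)\le h$, then $t$ is $h$-good.*

*Proof.* We use induction from the leaves upward and may assume that $t$ is solid. Write $W=W_t$. Replacing $Z$ by $Z\cap D_t$ preserves fullness. We then have $|W\setminus Z|\le48\sigma$ and $|N(Z)|\le51\sigma$.

Take a path decomposition $S_0=\emptyset,S_1,\dots,S_m=\emptyset$ of $G[Z]$ whose bags have size at most $h$, with consecutive bags differing in at most one vertex. Call its indices *times*. Let $L_\tau$ consist of the vertices of $Z$ that occur only before time $\tau$.

Among the cells of the light children of $t$, let $C_\tau$ be one that contains the most vertices of $S_\tau$. If there is no light child, let $C_\tau=\emptyset$. Define
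$$\ell(\tau)=|S_\tau\setminus C_\tau|,\qquad T_\tau=(S_\tau\setminus C_\tau)\cup N(C_\tau)\cup N(Z).$$
Then $|T_\tau|\le\ell(\tau)+54\sigma$. By the choice of $C_\tau$,
$$|S_\tau\cap D_s|\le h-\ell(\tau)\quad\text{for every light child }s. \tag{2}$$

The set $A_\tau=L_\tau\setminus(C_\tau\cup T_\tau)$ has all its neighbors in $T_\tau$. Theorem 5, applied in $G_t$, gives $P_\tau\in\mathcal N$ differing from $A_\tau\cap W$ in at most $140|T_\tau|$ vertices. Deleting these vertices and $T_\tau$ separates $P_\tau$ from $W\setminus P_\tau$. Moreover, $A_\tau$ and $L_\tau$ agree on $W\setminus T_\tau$. For the first and last times we instead choose $P_0=\emptyset$ and $P_m=W$.

Fix a level $\varphi$, and call a time $\tau$ *low* if $\ell(\tau)\le2\varphi$. Times $0$ and $m$ are low. Since $\sigma\le\varphi$ and $141\cdot56<8000$, every low time satisfies
$$|T_\tau|\le56\varphi,\qquad|P_\tau\mathbin\triangle(L_\tau\cap W)|\le8000\varphi,\qquad\operatorname{cut}(P_\tau,W\setminus P_\tau)\le8000\varphi. \tag{3}$$
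In particular, $P_\tau$ is a vertex of $\Gamma_\varphi$. Let $\tau<\tau'$ be consecutive low times, and put $F=P_\tau\mathbin\triangle P_{\tau'}$. It suffices to prove
$$\operatorname{cut}(F,D_t\setminus V_{2\varphi})\le c\varphi. \tag{4}$$

If $\tau'=\tau+1$, then $|F|\le16000\varphi+1$, and $F$ itself is a suitable separator.

Otherwise $\ell>2\varphi$ at all times strictly between $\tau$ and $\tau'$. Hence $h>2\varphi$, and $2\varphi$ is a level. Let $J$ consist of the vertices of $Z$ that occur only at these times, and put
$$Z'=J\setminus(C_\tau\cup C_{\tau'}\cup T_\tau\cup T_{\tau'}).$$
Then $N(Z')\subseteq T_\tau\cup T_{\tau'}$, so $|N(Z')|\le112\varphi$. We have $L_{\tau'}\setminus L_\tau\subseteq J\cup S_\tau$, and $W$ avoids $C_\tau\cup C_{\tau'}$. So every vertex of $(L_{\tau'}\setminus L_\tau)\cap W$ outside $Z'$ lies in $T_\tau\cup T_{\tau'}$. Together with (3), this gives
$$|F\setminus Z'|\le16112\varphi .$$

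By (2), every light child $s$ satisfies $w(Z'\cap D_s)\le h-2\varphi\le h_{2\varphi}$. By induction, every node in the subtree of a light child that is full for $Z'$ is $h_{2\varphi}$-good. In these subtrees, take the topmost nodes that are not full for $Z'$. Let $\mathcal Q$ consist of those among them whose cells meet $Z'$. By the definition of $Y_{h_{2\varphi}}$, a vertex of $Z'$ belongs to $V_{2\varphi}$ unless it lies in the cell of a node of $\mathcal Q$ or in the cell of the heavy child.

Now delete the following four sets:

- $F\setminus Z'$;
- $N(Z')$;
- $\bigcup_{u\in\mathcal Q}(N(D_u)\cap Z')$;
- the neighborhood of the cell of the heavy child, if there is one.

A path from $F$ that avoids these sets starts in $Z'\cap W$ and stays in $Z'$. It cannot enter the heavy cell or a cell of $\mathcal Q$. Therefore it stays in $V_{2\varphi}$. By Lemma 7, the number of deleted vertices is at most
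$$(16112+112+700\cdot112+3)\,\varphi<c\varphi.$$
This proves (4). ∎

We can now state the main result.

**Theorem 11.** *Given a planar graph $G$ on $n\ge2$ vertices and an integer $q$ with $1\le q\le\log n$, one can compute in time $n^{O(q)}$ a path decomposition whose width is $O((\log n)/q)$ times the pathwidth of $G$. In particular, a constant ratio is achieved in time $n^{O(\log n)}$.*

*Proof.* We treat the components separately, so assume that $G$ is connected. If $w(G)\le q$, Theorem 2 finds an optimal decomposition in time $2^{O(q^2)}n\le n^{O(q)}$.

Otherwise, for $k=q,q+1,\dots$, put $\sigma=\max\{3,\lceil k/q\rceil\}$. Then $k/q\le\sigma\le3k/q$. Compute a $\sigma$-decomposition and its good nodes, in time $n^{O(q)}$. Stop at the first $k$ for which every node is $k$-good.

Every node is full for $V(G)$. By Lemma 10, we therefore stop with $k\le w(G)$. At that point $Y_k(t)=V(G)$ for the root $t$. Lemma 9 provides a path decomposition with bags of size $O(k+\sigma\log n)=O(k(\log n)/q)$. ∎

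The *cutwidth* of a graph is the minimum, over all vertex orderings, of the maximum number of edges joining a prefix to the remaining vertices. We reduce it to pathwidth by the familiar replacement of vertices with cylindrical grids (compare [13]).

**Corollary 12.** *The guarantees of Theorem 11 also hold for the cutwidth of planar graphs.*

*Proof.* Delete isolated vertices and triple every edge. Let $\kappa$ be the cutwidth of the resulting plane multigraph. Subdivide every edge by a *midpoint*. Replace each original vertex $u$, of degree $d$, by a cylindrical grid with $d$ rings and $d$ rays. Attach its $d$ midpoints, in cyclic order, to the last ring, so that each extends one ray. The resulting graph $G'$ is planar and has polynomial size.

Follow an optimal ordering and sweep each cylinder two rings at a time. While sweeping the cylinder of $u$, keep in the bags the midpoints of the edges crossing the two gaps next to $u$. Since $d\le2\kappa$, this gives $w(G')\le6\kappa$.

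Conversely, take a path decomposition of $G'$ with bags of size at most $b$, whose first and last bags are empty. At a given time, call a vertex *past* if it occurs only earlier and *future* if it occurs only later. Order the vertices $u$ by the first time $\tau_u$ at which fewer than half of their midpoints are future. Consider a gap in this ordering, at the time $\tau_u$ of the last vertex before the gap. A vertex before the gap has fewer than half of its midpoints future. A vertex after the gap has at most half of them past.

Let $j_v$ count the vertices of the current bag in the cylinder of $v$ or among its $d$ midpoints. If $j_v<d/2$, then some ring and all but at most $j_v$ extended rays avoid the bag. Their union is connected. So these rays are all past if $v$ is before the gap, and all future if $v$ is after it. Call a midpoint *exceptional* for $v$ if it does not have this status. There are at most $2j_v$ exceptional midpoints for $v$, a bound that is trivial when $j_v\ge d/2$.

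The midpoint of every edge crossing the gap is exceptional for one of its ends. Hence at most $2\sum_vj_v\le4b$ edges cross the gap. Apply Theorem 11 to $G'$. ∎

**Corollary 13.** *Given a graph $G$ embedded in a surface of Euler genus $g$, its pathwidth can be approximated within a factor $O(g+1)$ in time $n^{O(\log n)}$.*

*Proof.* Consider a component with its induced cellular embedding, and suppose the surface is not the sphere. A shortest non-contractible cycle of its radial graph can be found in polynomial time [19]. If this cycle passes through $\theta$ vertices of $G$, then the component has a tangle of order $\theta$ [17], and hence treewidth at least $\theta-1$ [16]. Thus $\theta\le w(G)$.

Delete these vertices and put them in every bag used for this component. Each remaining component embeds in a surface of smaller Euler genus. After at most $g$ rounds all components are planar, and Theorem 11 applies. ∎

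## 6 Future work

The main open question is whether a constant ratio can be achieved in polynomial time. The logarithm in our exponent has a single source. Lemma 9 loses $O(\sigma)$ at each light child, which forces $\sigma=O(k/\log n)$, and a separation of order $k$ then needs logarithmically many ports. Letting the spacing of the ports grow with the level would reduce their number. It would also require compatible decompositions for all spacings, which we have not constructed.

It would also be interesting to know whether planar pathwidth has a quasi-polynomial time approximation scheme, and whether Theorem 11 extends to graphs excluding a fixed minor. Both questions can be asked for treedepth as well, which Kühn [8] recently proved NP-hard, under Turing reductions, on planar graphs of maximum degree three. For general graphs, constant ratios are excluded by [5] unless P = NP; see [6] for the earlier approximation algorithms based on separators.
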